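\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[theorem]{Definition}
\newtheorem{Remark}[theorem]{Remark}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\fa}{\mathfrak a}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\fC}{\mathfrak C}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\gap}{\mathsf m}
\newcommand{\wt}{\mathsf e}
\newcommand{\sd}{\mathsf d}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}

\title[Orbit counting with a contracting element]{Orbit counting and a local limit theorem for discrete subgroups with a contracting element}
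\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Ga$ be a Zariski dense discrete subgroup of a connected semisimple real algebraic group, let $N(T)$ count its orbit points in a Riemannian ball of radius $T$, and let $\delta$ be its critical exponent. We assume that $\Ga$ is virtually torsion-free and has a contracting element for some left-invariant metric quasi-isometric to the orbit metric. In a simple group, transverse subgroups of every type have such elements, and so do many groups that are not transverse. We prove that $e^{-\delta T}N(T)$ either converges to a positive finite limit or tends to zero on average. In the first case the full Cartan projections satisfy a Gaussian local limit theorem and the Cartan flags equidistribute. Thus an averaged lower bound on $N(T)$, which is plainly necessary, takes the place of the local mixing hypothesis in earlier work.
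\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
For a discrete group of isometries of a rank-one symmetric space, Roblin's theorem shows that purely exponential orbit growth implies an exact asymptotic. We prove this for Riemannian balls in arbitrary rank. The groups we treat need not be regular in any Cartan direction, so their Cartan projections need not be almost additive along geodesics of the group. We also show that purely exponential growth forces a local limit theorem for the full Cartan projection.

\medskip
Let $G$ be a noncompact connected semisimple real algebraic group, with Cartan decomposition $G=K\exp(\fa^+)K$, simple roots $\Pi$ and full flag variety $\F=G/P$. A Weyl-group invariant inner product on $\fa$ gives a Riemannian distance on $G/K$ with $d(o,go)=\|\mu(g)\|$, where $o=eK$ and $\mu:G\to\fa^+$ is the Cartan projection. For a Zariski dense discrete subgroup $\Ga<G$, set
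$$
N(T):=\#\{\ga\in\Ga:d(o,\ga o)\le T\},\qquad \delta:=\limsup_{T\to\infty}\tfrac1T\log N(T)>0.
$$

\subsection*{Contracting elements}
By a \emph{length} on $\Ga$ we mean a symmetric subadditive function $|\cdot|:\Ga\to[0,\infty)$ with $|e|=0$ such that, for some $C\ge1$,
$$
C^{-1}\|\mu(\ga)\|-C\le|\ga|\le C\|\mu(\ga)\|+C\qquad(\ga\in\Ga).
$$
Write $\sd(x,x')=|x^{-1}x'|$ for the associated pseudo-metric.

\begin{Def}\label{def.con}
We say that $\Ga$ \emph{has a contracting element} if there are a length, an element $b\in\Ga$ of infinite order and $C_0>0$ with the following properties.
\begin{enumerate}
\item[(C1)] $|b^{m+n}|\ge|b^m|+|b^n|-C_0$ for all $m,n\ge0$.
\item[(C2)] If $p,p'$ are points of $\langle b\rangle$ nearest to $x,x'\in\Ga$, and $\sd(p,p')\ge C_0$, then
$\sd(x,x')\ge\sd(x,p)+\sd(p,p')+\sd(p',x')-C_0$.
\end{enumerate}
\end{Def}

These are the usual properties of a strongly contracting isometry of a geodesic space \cite{BBF,Yang}. The length is auxiliary: counting is always done in the Riemannian distance. Examples include:
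\begin{enumerate}
\item $\theta$-transverse subgroups, when $\theta\subset\Pi$ meets every noncompact simple factor of $G$ (Lemma \ref{lem.tr});
\item finitely generated, quasi-isometrically embedded subgroups that are hyperbolic, relatively hyperbolic, or act geometrically on a CAT(0) space with a rank-one isometry;
\item subgroups of $\operatorname{PSL}_n(\R)$ that preserve a properly convex domain and contain a rank-one automorphism, with the Hilbert length \cite{Isl}.
\end{enumerate}
Throughout, we assume that
\begin{equation}\label{eq.H}
\begin{gathered}
\text{$\Ga<G$ is Zariski dense, discrete, virtually torsion-free,}\\
\text{and has a contracting element.}
\end{gathered}
\end{equation}

\subsection*{Counting in Riemannian balls}
\begin{theorem}\label{thm.cnt}
Exactly one of the following holds as $T\to\infty$.
\begin{enumerate}
\item[(a)] There is $c\in(0,\infty)$ such that $N(T)\sim ce^{\delta T}$.
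\item[(b)] $\displaystyle\frac1T\int_0^Te^{-\delta t}N(t)\,dt\to0$.
\end{enumerate}
\end{theorem}

In particular, $(s-\delta)\sum_\ga e^{-s\,d(o,\ga o)}$ always has a finite limit as $s\downarrow\delta$, and (a) holds exactly when this limit is nonzero. A lower bound $N(T)\gg e^{\delta T}$ on a set of radii of positive upper density already implies (a).

\subsection*{The local limit theorem}
Let $u\in\fa^+$ be the unit vector in the direction of maximal growth of $\Ga$ (see Section \ref{sec.pre}), and put $\psi=\delta\langle u,\cdot\rangle$. For $g\in G$, write
$$
\mu(g)=t_gu+z_g,\qquad t_g\in\R,\quad z_g\in u^\perp,
$$
and let $x_g,y_g\in\F$ be the forward and backward Cartan flags of $g$.

\begin{theorem}\label{thm.llt}
In case \textup{(a)}, the vector $u$ lies in the interior of $\fa^+$. There are a $(\Ga,\psi)$-Patterson-Sullivan probability measure $\nu$ on $\F$ and a positive multiple $J$ of a nondegenerate centered Gaussian density on $u^\perp$ such that, for all $\kappa_1,\kappa_2\in C(\F)$ and $F\in C_c(\R\times u^\perp)$, the following hold.
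\begin{enumerate}
\item
\begin{multline*}
\lim_{T\to\infty}e^{-\delta T}\sum_{\ga\in\Ga}\kappa_1(x_\ga)\kappa_2(y_\ga)F\Bigl(t_\ga-T,\frac{z_\ga}{\sqrt T}\Bigr)\\
=\nu(\kappa_1)\nu(\kappa_2)\int_{\R\times u^\perp}e^{\delta t}F(t,z)J(z)\,dt\,dz.
\end{multline*}
\item With $c=\delta^{-1}\int_{u^\perp}J(z)e^{-\delta\|z\|^2/2}\,dz$,
$$
\lim_{T\to\infty}e^{-\delta T}\sum_{d(o,\ga o)\le T}\kappa_1(x_\ga)\kappa_2(y_\ga)=c\,\nu(\kappa_1)\nu(\kappa_2).
$$
\end{enumerate}
\end{theorem}

\subsection*{Applications to transverse and Anosov groups}
Finitely generated linear groups are virtually torsion-free. Lemma \ref{lem.tr} therefore gives the following.

\begin{corollary}
Let $G$ be simple, and let $\Ga<G$ be Zariski dense and either $\theta$-Anosov, relatively $\theta$-Anosov, or $\theta$-transverse and virtually torsion-free, for some nonempty $\theta\subset\Pi$. Then Theorems \ref{thm.cnt} and \ref{thm.llt} hold for $\Ga$.
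\end{corollary}

Here the conclusions concern $\mu$ and the full flag variety, although the assumptions on $\Ga$ involve only the roots in $\theta$.

\begin{Remark}
Both alternatives occur. Zariski dense Borel Anosov groups satisfy (a) \cite{Sam,ELO1}, and (b) holds whenever the Poincar\'e series converges at $\delta$. The contracting element cannot be omitted, since $e^{-\delta T}N(T)\to\infty$ for lattices of higher rank \cite{EM}.
\end{Remark}

\begin{Remark}
In rank one, Roblin shows that $e^{-\delta T}N(T)\to0$ whenever (a) fails. We obtain this only on average, and we do not know whether it holds pointwise under \eqref{eq.H}. We also do not decide which alternative holds for a given group, and we do not treat tubes of fixed width.
\end{Remark}

\subsection*{Related work}
In rank one, (a) is equivalent to finiteness of the Bowen-Margulis-Sullivan measure \cite{Ro}. For infinite covolume in higher rank, Riemannian balls were treated by Quint \cite{Q2} for Schottky groups, by Thirion \cite{Thi} for ping-pong groups, and by Sambarino \cite{Sam} and Edwards-Lee-Oh \cite{ELO1} for Borel Anosov groups.

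Our starting point is the paper \cite{ELO} of Edwards, Lee and Oh. They consider $\theta$-transverse groups and assume local mixing. From it they derive limit formulas of the shape in Theorem \ref{thm.llt}, as well as tube counts and error terms, for the partial Cartan projection $\mu_\theta$. Local mixing is known for Anosov groups and, by Kim-Oh-Pan \cite{KOP}, for certain cusped surface groups. Canary, Zhang, Zhu and Zimmer \cite{CZZZ} count elements of relatively Anosov groups by linear forms in $\mu_\theta$. These works rely on the almost additivity of $\mu_\theta$ along geodesics of the group, and $\|\mu_\theta\|$ is the Riemannian distance only when $\theta=\Pi$. To our knowledge, Theorem \ref{thm.cnt} is new even for $\theta$-Anosov groups with $\theta\ne\Pi$.

Yang \cite{Yang} studies purely exponential growth in a metric for which the group has a contracting element. The Riemannian metric of a higher rank symmetric space has no contracting isometries. Our counting sums involve negative powers of norms of matrix products, for which the usual spectral gap can fail; see Rush \cite{Rush}.

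\subsection*{Proof strategy and organization}
We first replace $\Ga$ by a free monoid, using the projection axioms of Bestvina, Bromberg, Fujiwara and Sisto \cite{BBFS}. The weight $e^{-\psi(\mu(w))}$ of a word is supermultiplicative, but cancellation inside a word can make it far from multiplicative. If (b) fails, supermultiplicativity produces a stationary process that dominates these weights. Kingman's theorem for this process shows that a positive proportion of the weight comes from words that can be cut into blocks without cancellation. The cuts are analogues of the regeneration times of Sznitman-Zerner \cite{SZ} and the cone points of Campanino-Ioffe-Velenik \cite{CIV}. The growth assumption then forces the blocks to have a finite first moment and a finite transverse second moment, and renewal theory applies. Finally, we show that all other words are negligible at every radius, by hiding each of them inside a long block.

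Section \ref{sec.pre} collects estimates for Cartan projections. Section \ref{sec.free} constructs the free monoid, and Section \ref{sec.cut} the cuts. Section \ref{sec.ren} develops the renewal theory of the blocks. Section \ref{sec.main} proves Theorems \ref{thm.cnt} and \ref{thm.llt}.

\section{Cartan projections and Cartan flags}\label{sec.pre}
Let $\mathrm i$ be the opposition involution, and let $\omega_\alpha$ $(\alpha\in\Pi)$ be the fundamental weights. Each $\omega_\alpha\circ\mu$ is subadditive, and
\begin{equation}\label{eq.lip}
\|\mu(g_1gg_2)-\mu(g)\|\le\|\mu(g_1)\|+\|\mu(g_2)\|.
\end{equation}

\subsection*{Products of contractions}
Let $\theta\subset\Pi$ be nonempty with $\mathrm i\theta=\theta$. As in \cite[Section 2]{ELO}, let $\F_\theta=G/P_\theta$, with a $K$-invariant distance $d$, and let $\mu_\theta$ and $\sigma_\theta:G\times\F_\theta\to\fa_\theta$ be the partial Cartan projection and partial Iwasawa cocycle. Fix a decomposition $g=k_g\exp(\mu(g))k'_g$ for each $g$, let $w_0$ represent the longest Weyl element, and put
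$$
x_g=k_gP_\theta,\qquad y_g=(k'_g)^{-1}w_0P_\theta,\qquad \gap(g)=\min_{\alpha\in\theta}\alpha(\mu(g)).
$$
We call a set of pairs of flags \emph{transverse} if all its pairs are in general position.

\begin{lemma}\label{lem.prod}
For each compact transverse set $Q$ there is $C_Q\ge1$ such that the following hold.
\begin{enumerate}
\item If $(\xi,y_g),(\xi',y_g)\in Q$, then
\begin{gather*}
d(g\xi,x_g)\le C_Qe^{-\gap(g)},\qquad d(g\xi,g\xi')\le C_Qe^{-\gap(g)}d(\xi,\xi'),\\
\|\sigma_\theta(g,\xi)-\mu_\theta(g)\|\le C_Q,\qquad\|\sigma_\theta(g,\xi)-\sigma_\theta(g,\xi')\|\le C_Qd(\xi,\xi').
\end{gather*}
\item If $(x_h,y_g)\in Q$, then
$$
\|\mu_\theta(gh)-\mu_\theta(g)-\mu_\theta(h)\|\le C_Q,\qquad\gap(gh)\ge\gap(g)+\gap(h)-C_Q,
$$
and
\begin{gather}
d(x_{gh},x_g)\le C_Qe^{-\gap(g)},\label{eq.p1}\\
d(y_{gh},y_h)+d(x_{gh},gx_h)+\|\mu_\theta(gh)-\mu_\theta(h)-\sigma_\theta(g,x_h)\|\le C_Qe^{-\gap(h)}.\label{eq.p2}
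\end{gather}
\item There is $C>0$ such that, for arbitrary $g,h\in G$, \eqref{eq.p1} holds with $Ce^{C\|\mu(h)\|}$ in place of $C_Q$, and \eqref{eq.p2} holds with $Ce^{C\|\mu(g)\|}$ in place of $C_Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
These estimates are standard; compare \cite[Lemma 3.4]{ELO} and \cite[Appendix A]{BPS}. For $\alpha\in\theta$, work in the Tits representation, whose highest weight $\chi_\alpha$ is a multiple of $\omega_\alpha$. A flag determines, up to sign, a unit vector $v_\xi$ and a unit linear form $\lambda_\xi$. We have $\log\|g\|=\chi_\alpha(\mu(g))$, $\log\|gv_\xi\|=\chi_\alpha(\sigma_\theta(g,\xi))$ and
$$
g/\|g\|=\pm v_{x_g}\otimes\lambda_{y_g}+O(e^{-\alpha(\mu(g))}).
$$
On $Q$, the number $|\lambda_\eta(v_\xi)|$ is bounded below. Hence $\|gv_\xi\|\asymp\|g\|$ in (1), and $\|gh\|\asymp\|g\|\|h\|$ in (2). In (3), use $\|gv\|\ge\|v\|/\|g^{-1}\|$ and the analogous bound for $h$ instead. The inequalities follow by substituting the displayed expansion for $g$ or $h$. For the contraction and gap estimates, also use $\|\wedge^2g\|=\|g\|^2e^{-\alpha(\mu(g))}$ and submultiplicativity of this norm.
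\end{proof}

\subsection*{Zariski dense semigroups}
The Zariski closure of a subsemigroup of $G$ is a group. A Zariski dense subsemigroup contains loxodromic elements, and their Jordan projections $\lambda(g)$ generate a dense subgroup of $\fa$; these results of Benoist are \cite[Theorems 6.36 and 7.4]{BQ}. We also use the theorem of Guivarc'h-Raugi and Goldsheid-Margulis \cite[Theorem 10.9]{BQ}. It says that, if the $g_i$ are independent with a common law that has a finite first moment and whose support generates a Zariski dense semigroup, then $\mu(g_1\cdots g_n)/n$ converges almost surely to a constant vector in $\operatorname{int}\fa^+$.

\subsection*{The direction of maximal growth}
By Quint \cite{Q1}, the growth indicator $\psi_\Ga$ is concave and $\mathrm i$-invariant, and its maximum on the unit sphere is $\delta$. The maximum is attained at a unique $u\in\fa^+$, and $\psi_\Ga\le\psi:=\delta\langle u,\cdot\rangle$; see also \cite[Lemma 5.1]{ELO}. Consequently $\mathrm iu=u$ and
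\begin{equation}\label{eq.crit}
\sum_{\ga\in\Ga}e^{-\psi(\mu(\ga))-\e\|\mu(\ga)\|}<\infty\qquad\text{for every }\e>0.
\end{equation}

\section{Contracting elements and a free monoid}\label{sec.free}

\begin{lemma}\label{lem.tr}
Let $\Ga$ be Zariski dense and $\theta$-transverse, where $\theta$ meets every noncompact simple factor of $G$. Then $\Ga$ has a contracting element.
\end{lemma}

\begin{proof}
We may assume that $\theta=\mathrm i\theta$. The hypothesis on $\theta$ makes $|\ga|=\sum_{\alpha\in\theta}\omega_\alpha(\mu(\ga))$ a length. Write $\ga_n\to\xi$ if $\ga_n\to\infty$ and $x_{\ga_n}\to\xi$. Distinct limit flags are in general position. So Lemma \ref{lem.prod} shows that, if $\ga_n^{-1}\to\eta$ and $\ga'_n\to\xi\ne\eta$, then
\begin{equation}\label{eq.add}
|\ga_n\ga'_n|=|\ga_n|+|\ga'_n|+O(1)
\end{equation}
and $d(x_{\ga_n\ga'_n},x_{\ga_n})\to0$. The same holds if $\ga'_n$ is bounded. Let $b\in\Ga$ be loxodromic, with fixed flags $b^\pm$. Then (C1) follows.

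Let $\Ga_b$ be the set of elements for which $e$ is a nearest point of $\langle b\rangle$. Suppose that $x_n\in\Ga_b$ and $x_n\to b^+$. For fixed $m$ we have $b^{-m}x_n\to b^+$. Hence $|x_n|\ge|b^m|+|b^{-m}x_n|-C$ for large $m$ and then large $n$, with $C$ independent of $m$. This contradicts $|b^{-m}x_n|\ge|x_n|$. Likewise $\Ga_b$ does not accumulate at $b^-$.

If (C2) failed, there would be $x_n,x'_n\in\Ga_b$ and $|m_n|\to\infty$ such that $|x_n^{-1}b^{m_n}x'_n|-|x_n|-|b^{m_n}|-|x'_n|\to-\infty$. Along a subsequence, two applications of \eqref{eq.add} exclude this.
\end{proof}

\begin{proposition}\label{prop.free}
Under \eqref{eq.H}, there is a set $\A\subset\Ga$ that freely generates a monoid $\A^*$ and has the following properties.
\begin{enumerate}
\item $\|\mu(a)\|\ge1$ for $a\in\A$. For a word $w=a_1\cdots a_n$, the quantity $\ell(w):=\sum_i\|\mu(a_i)\|$ satisfies $\|\mu(w)\|\le\ell(w)\ll\|\mu(w)\|$.
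\item $\A=\Ga_1a_0$, where $a_0\in\Ga$ and $\Ga_1\subset\Ga$ is a Zariski dense monoid.
\item There are finitely many $f_i,f'_j\in\Ga$ and subsets $\A_i,\A'_j\subset\A$ with the following property. Let $W_{ij}$ be the set of words with first letter in $\A_i$ and last letter in $\A'_j$. Outside a set having $O(T)$ elements with $\|\mu\|\le T$, the sets $f_iW_{ij}f'_j$ partition $\Ga$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{The axis.} Balls for $\sd$ are finite, so (C1) gives $|b^n|\asymp|n|$ for large $|n|$. By (C2), nearest-point projection to $\langle b\rangle$ is coarsely Lipschitz, and
$$
\sd(x,x')=\sd(x,p)+\sd(p,x')+O(1)\qquad(x'\in\langle b\rangle).
$$
Thus a point that is nearest to $x$ up to a bounded error lies near $p$. It follows that (C1) and (C2) pass to commensurable cyclic subgroups. Let $\Ga'$ be a torsion-free subgroup of finite index. We may assume that $b\in\Ga'$, and we work in $\Ga'$.

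Suppose that $x,x'\in g\langle b\rangle$ have distant projections $p,p'$. Then many points $x''$ between them in $g\langle b\rangle$ have a projection $p''$ at distance at least $C_0$ from $p$ and $p'$. By (C2) and (C1),
$$
\sd(x,x')+2\sd(x'',p'')-2C_0\le\sd(x,x'')+\sd(x'',x')\le\sd(x,x')+C_0.
$$
So $|(p'')^{-1}x''|\le2C_0$. Two of these elements coincide, and hence $g$ lies in the commensurator $E$ of $\langle b\rangle$. Conversely, if $g\in E$, the projection of $g\langle b\rangle$ is unbounded, so $\langle b\rangle g\langle b\rangle$ meets the ball of radius $2C_0$. Thus $\langle b\rangle$ has finite index in $E$. Being torsion-free, $E$ is cyclic, and we may assume that $E=\langle b\rangle$.

\emph{Projections.} For distinct cosets $X,Y\in\Ga'/E$, the projection $\pr_Y(X)\subset Y$ now has uniformly bounded diameter. Suppose that $\pr_Y(X)$ and $\pr_Y(Z)$ are far apart, and let $p\in\pr_Y(Z)$. Then (C2) gives
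$$
\sd(x,z)=\sd(x,p)+\sd(p,z)+O(1)\qquad(x\in X,\ z\in Z).
$$
Minimizing in $z$ shows that $\pr_Z(X)$ is near $\pr_Z(Y)$. The formula also shows that there are only finitely many such $Y$ for given $X,Z$. These are the projection axioms of \cite{BBF}.

By \cite[Theorem 4.1 and its proof]{BBFS}, projections satisfying these axioms can be changed equivariantly, by a bounded amount, so that $\pr_Z(X)=\pr_Z(Y)$ whenever $\pr_Y(X)$ and $\pr_Y(Z)$ are far apart. Each coset is a copy of $\mathbb Z$, and we replace each projection by its least point. Define $\angle_Y(X,Z)\in\mathbb Z$ by $\pr_Y(Z)=\pr_Y(X)b^{\angle_Y(X,Z)}$. For all large integers $k$,
\begin{equation}\label{eq.sp}
|\angle_Y(X,Z)|\ge k/2\ \Longrightarrow\ \pr_Z(X)=\pr_Z(Y)\text{ and }\pr_X(Z)=\pr_X(Y),
\end{equation}
and the sets $[X,Z]:=\{Y\ne X,Z:|\angle_Y(X,Z)|\ge k\}$ are finite.

As in \cite{BBFS}, for $Y\in[X,Z]$ we have
\begin{equation}\label{eq.split}
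[X,Z]=[X,Y]\sqcup\{Y\}\sqcup[Y,Z].
\end{equation}
Indeed, if $V\in[X,Y]$, then $\pr_Y(V)=\pr_Y(X)$, so $\pr_V(Y)=\pr_V(Z)$ and $V\in[X,Z]$. The case $V\in[Y,Z]$ is symmetric, and both cannot occur. Conversely, if $V\in[X,Z]$ and $V\ne Y$, then $|\angle_Y(V,Z)|$ or $|\angle_Y(X,V)|$ is at least $k/2$. By \eqref{eq.sp}, $V$ lies in $[X,Y]$ or $[Y,Z]$, respectively.

\emph{A normal form.} By \eqref{eq.split}, distinct cosets $X,Z$ are joined by a sequence $X=Y_0,\dots,Y_n=Z$ with $[Y_{j-1},Y_j]=\emptyset$ and $|\angle_{Y_j}(Y_{j-1},Y_{j+1})|\ge k$. In any such sequence, induction with \eqref{eq.sp} gives
\begin{equation}\label{eq.loc}
\pr_{Y_j}(Y_0)=\pr_{Y_j}(Y_{j-1}),\qquad\pr_{Y_j}(Y_n)=\pr_{Y_j}(Y_{j+1}),
\end{equation}
with all the cosets distinct. So \eqref{eq.split} shows that the sequence is determined by its endpoints. Put
$$
\mathcal H=\{h\in\Ga'\setminus E:\pr_E(hE)=e,\ \pr_{hE}(E)=h,\ [E,hE]=\emptyset\}.
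$$
Applying the above to $E$ and $\ga E$, we see that $\Ga'\setminus E$ is in bijection with the set of expressions
\begin{equation}\label{eq.nf}
\ga=b^{i_0}h_1b^{i_1}\cdots h_nb^{i_n},\qquad n\ge1,\quad h_j\in\mathcal H,\quad|i_1|,\dots,|i_{n-1}|\ge k.
\end{equation}
In particular, $\A_0=\{b^ih:|i|\ge k,\ h\in\mathcal H\}$ freely generates a monoid.

Let $w$ be a word in $\A_0$, and let $a=b^ih\in\A_0$. By \eqref{eq.loc}, the points of $wE$ nearest to $e$ and $wa$ are within bounded distance of $w$ and $wb^i$. So (C2) gives $|wa|\ge|w|+|b^i|+|h|-C$, with $C$ independent of $k$. For large $k$, it follows that $|a_1\cdots a_n|\ge\frac12\sum|a_j|$ and that all $|a_j|$ are large. This gives (1) for $\A_0$, and hence for any alphabet made of words in $\A_0$.

\emph{Regrouping.} Fix $h_0\in\mathcal H$. Then $h_0^{-1}\in\mathcal H$ and $h_0^{-1}\ne h_0$. Put $a_0=b^kh_0^{-1}$, let $\Ga_1$ be the monoid generated by $\A_0\setminus\{a_0\}$, and set $\A=\Ga_1a_0$. Words in $\A_0$ ending with $a_0$ factor uniquely over $\A$. The group generated by $\Ga_1$ contains $b$ and $\mathcal H$, so it is $\Ga'$. This gives (2).

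For $\ga$ as in \eqref{eq.nf}, let $\epsilon,\epsilon'\in\{\pm1\}$ be the signs of $i_0,i_n$, with zero counted as positive. Put $I_{1}=[k,\infty)$ and $I_{-1}=(-\infty,-k-1]$. For fixed signs, the map $\ga\mapsto b^{\epsilon k}\ga b^{\epsilon'k}h_0a_0$ is a bijection onto the set of words in $\A_0$ with at least three letters that begin with some $b^ih$, $i\in I_\epsilon$, and end with $(b^jh_0)a_0$, $j\in I_{\epsilon'}$. These are conditions on the first and last letters in $\A$. Allowing two letters adds only a subset of $Eh_0a_0$. Translating on the left by representatives of $\Ga/\Ga'$ proves (3).
\end{proof}

\section{Cuts and blocks}\label{sec.cut}
From now on, $\theta=\{\alpha\in\Pi:\alpha(u)>0\}$. Then $\mathrm i\theta=\theta$, and $\psi$ is a positive combination of the $\omega_\alpha$, $\alpha\in\theta$. In particular, $\psi\circ\mu=\psi\circ\mu_\theta$. For $g\in\Ga$ and $\mathcal X\subset\Ga$, set
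$$
\wt(g)=e^{-\psi(\mu(g))},\qquad\wt(\mathcal X)=\sum_{g\in\mathcal X}\wt(g).
$$
Subadditivity of $\psi\circ\mu$ gives
\begin{equation}\label{eq.super}
\wt(gg')\ge\wt(g)\wt(g').
\end{equation}

\begin{lemma}\label{lem.code}
If $\mathcal X\subset\Ga$ freely generates a monoid, then $\wt(\mathcal X)\le1$. In particular, $\wt(\A^n)\le1$, and the nonempty words with $\ell\le T$ have total weight at most $T$.
\end{lemma}

\begin{proof}
Otherwise $\sum_{g\in\mathcal X}\wt(g)e^{-\e\|\mu(g)\|}>1$ for some $\e>0$. The summand is supermultiplicative, so its sum over the monoid diverges. This contradicts \eqref{eq.crit}. A word with $\ell\le T$ has at most $T$ letters.
\end{proof}

\emph{For the rest of the paper, we assume that alternative \textup{(b)} of Theorem \ref{thm.cnt} fails.} Put
$$
\cW_T(M)=\{w\in\A^*:\ell(w)\le MT,\ \|z_w\|\le M\sqrt T\}.
$$
Call $\mathcal X\subset\A^*$ \emph{thick} if $\limsup_{T\to\infty}T^{-1}\wt(\mathcal X\cap\cW_T(M))>0$ for some $M$.

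\begin{lemma}\label{lem.thick}
The set $\A^*$ is thick.
\end{lemma}

\begin{proof}
We have $\delta\int_0^Te^{-\delta t}N(t)\,dt\le\sum_{\|\mu(\ga)\|\le T}e^{-\delta\|\mu(\ga)\|}$. By Proposition \ref{prop.free}(3) and \eqref{eq.lip}, there are $c>0$ and arbitrarily large $T$ such that
$$
\sum_{w\in\A^*,\ \|\mu(w)\|\le T}e^{-\delta\|\mu(w)\|}\ge cT.
$$
The summand is $\wt(w)e^{-\delta(\|\mu(w)\|-t_w)}$. By Lemma \ref{lem.code}, the words with $\|\mu(w)\|-t_w>M$ contribute $O(e^{-\delta M}T)$. The others have $\|z_w\|^2\le2MT$. Take $M$ large.
\end{proof}

\subsection*{A dominating stationary process}
\begin{lemma}\label{lem.stat}
There is a shift-invariant probability measure $\mathbb P$ on $\A^{\mathbb Z}$ with $\int\ell(\omega_0)\,d\mathbb P<\infty$ such that, for all $n$ and all $w\in\A^n$,
$$
\wt(w)\ll\mathbb P\{\omega_0\cdots\omega_{n-1}=w\}.
$$
\end{lemma}

\begin{proof}
Consider large $T$ for which the words with $\ell\le T$ have weight at least $cT$. Give the mass $\wt(w')$ to each pair consisting of a word $w'$ with $\ell(w')\le3T$ and a position in $w'$. Regard the pair as a sequence with that position at the origin, padded by a dummy symbol. By \eqref{eq.super} and Lemma \ref{lem.code}, the total mass lies between $c^2T^2/2$ and $9T^2$. Let $\mathbb P_T$ be the normalized measure.

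The pairs with a first or last position have mass at most $6T$. Hence the shift changes $\mathbb P_T$ by $O(1/T)$ in total variation, and the dummy symbol occurs at a given coordinate with probability $O(1/T)$. The mean of $\ell(\omega_0)$ is at most $18/c^2$. Since $\ell$ is proper on $\A$, the measures $\mathbb P_T$ are tight. If $\ell(w)\le T$, the words $w_1ww_2$ with $\ell(w_i)\le T$ show, by \eqref{eq.super}, that the cylinder of $w$ has measure at least $c^2\wt(w)/9$. Any weak limit has the required properties.
\end{proof}

\subsection*{Connecting letters}
The next lemma is a form of the argument of Abels-Margulis-Soifer \cite{AMS}.

\begin{lemma}\label{lem.conn}
There are a pair $(\xi_0,\eta_0)$ in general position, a compact transverse set $Q_0$ and $\e_0>0$ with the following property. For each $M$ there is a finite set $\mathcal E_M\subset\A$ which contains, for any $\xi,\eta\in\F_\theta$, letters $a,a'$ such that
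\begin{gather*}
\gap(a)\ge M,\qquad d(x_a,\xi_0)\le1/M,\qquad B(\xi,\e_0)\times\{y_a\}\subset Q_0,\\
\gap(a')\ge M,\qquad d(y_{a'},\eta_0)\le1/M,\qquad\{x_{a'}\}\times B(\eta,\e_0)\subset Q_0.
\end{gather*}
\end{lemma}

\begin{proof}
By Zariski density and compactness, there are a finite set $F\subset\Ga_1$ and a compact transverse set $Q'$ such that every pair $(\xi,\eta)$ satisfies $(f\xi,\eta)\in Q'$ for some $f\in F$. Let $g\in\Ga_1$ be loxodromic, with fixed flags $g^\pm$. Choose $f_0\in F$ with $(f_0a_0g^+,g^-)\in Q'$, and put $\xi_0=g^+$ and $\eta_0=(f_0a_0)^{-1}g^-$.

Let $\mathcal E_M$ consist of the letters $a=g^nfa_0$ and $a'=fg^nf_0a_0$, for $f\in F$ and one large $n$. As $n\to\infty$, their gaps tend to infinity, and
$$
(x_a,y_a)\to(\xi_0,(fa_0)^{-1}g^-),\qquad(x_{a'},y_{a'})\to(fg^+,\eta_0).
$$
Take for $Q_0$ a compact transverse neighborhood of $Q'\cup\bigcup_f(fa_0)^{-1}Q'$.
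\end{proof}

\subsection*{Cones and cuts}
Choose $r>0$ such that $Q=\overline B(\xi_0,2r)\times\overline B(\eta_0,2r)$ is transverse. For a large constant $C_1$, define
\begin{align*}
\fC^+&=\{g\in G:d(x_g,\xi_0)+C_1e^{-\gap(g)}\le r\},\\
\fC^-&=\{g\in G:d(y_g,\eta_0)+C_1e^{-\gap(g)}\le r\}.
\end{align*}
We require that $C_1\ge2C_Q$ and that elements of $\fC^\pm$ have gap at least $C_Q+1$. Since $\frac12+\frac1e<1$, Lemma \ref{lem.prod}(2) gives
\begin{equation}\label{eq.rule}
g\in\fC^+\cap\fC^-,\quad d(x_h,\xi_0)\le2r,\quad\gap(h)\ge C_Q+1\ \Longrightarrow\ gh\in\fC^+.
\end{equation}
This applies to every $h\in\fC^+$. The mirror statement holds for $\fC^-$.

Let $U=\overline B(\xi_0,r)$. By Lemma \ref{lem.prod}(1), every $g\in\fC^+\cap\fC^-$ maps $U$ into itself. After increasing $C_1$, we may assume that each such $g$ is $\frac14$-Lipschitz on $U$ and satisfies $\psi(\sigma_\theta(g,\cdot))\ge1$ there.

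Let $\cR$ be the set of nonempty words all of whose nonempty prefixes lie in $\fC^+$. Let $\cL$ be the set of nonempty words all of whose nonempty suffixes lie in $\fC^-$. Put $\cS=\cL\cap\cR$. By \eqref{eq.rule},
\begin{equation}\label{eq.mult}
\cS\cR\subset\cR,\qquad\cL\cS\subset\cL,\qquad\cS\cS\subset\cS.
\end{equation}
A \emph{cut} of a word is a factorization $w=w'w''$ with $w'\in\cL$ and $w''\in\cR$. Denote by $\mathcal P$, $\B$ and $\mathcal Q$ the sets of words without cuts in $\cL$, $\cS$ and $\cR$, respectively. We call the elements of $\B$ \emph{blocks}.

\begin{lemma}\label{lem.fact}
The set $\B$ freely generates the semigroup $\cS$. The map $(p,s,q)\mapsto psq$ is a bijection from $\mathcal P\times\B^*\times\mathcal Q$ onto the set of words that have a cut.
\end{lemma}

\begin{proof}
The set $\cR$ is closed under taking nonempty prefixes, and $\cL$ under taking nonempty suffixes. So the factor between two cuts lies in $\cS$, and a cut lying strictly inside a factor is a cut of that factor. Conversely, suppose that a word is divided at some of its cuts. By \eqref{eq.mult}, a cut of one of the pieces is a cut of the word. Thus dividing at all cuts gives a factorization $ps_1\cdots s_nq$ of the stated kind. In any such product, \eqref{eq.mult} shows that the division points are cuts, and there are no others. The same argument applies to words in $\cS$.
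\end{proof}

By Lemma \ref{lem.prod}(2), a product of $n$ blocks has gap at least $n$. By Lemma \ref{lem.code}, $\wt(\B^n)\le1$.

\begin{proposition}\label{prop.thick}
The set $\cS$ is thick.
\end{proposition}

\begin{proof}
Call a word $w$ \emph{$D$-steady} if every prefix $w'$ satisfies $\ell(w')\le D$ or $d(x_{w'},x_w)<\e_0$, and every suffix $w''$ satisfies $\ell(w'')\le D$ or $d(y_{w''},y_w)<\e_0$.

For $\mathbb P$-almost every $\omega$, we have $\ell(\omega_n)=o(n)$, and $\gap(\omega_0\cdots\omega_{n-1})/n$ converges by Kingman's theorem. If the limit is positive, Lemma \ref{lem.prod}(3) shows that the flags $x_{\omega_0\cdots\omega_{n-1}}$ form a Cauchy sequence. The same argument applies to the flags $y_{\omega_{-n}\cdots\omega_{-1}}$. By stationarity and Lemma \ref{lem.stat}, for each $c'>0$,
\begin{equation}\label{eq.steady}
\lim_{D\to\infty}\limsup_{n\to\infty}\wt\bigl(\{w\in\A^n:\gap(w)\ge c'n,\ w\text{ is not $D$-steady}\}\bigr)=0.
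\end{equation}

By Lemma \ref{lem.thick}, there are $c,M_0>0$ and arbitrarily large $T$ with $\wt(\cW_T(M_0))\ge4cT$. Discard the words with at most $cT$ letters, which have weight at most $cT+1$. Each remaining word has at most $M_0T$ letters, and satisfies $t_w\gg T$ and $\|z_w\|\le M_0\sqrt T$. By the definition of $\theta$, it has $\gap(w)\gg T$. So \eqref{eq.steady} gives $D$, independent of $T$, such that the remaining $D$-steady words have weight at least $cT$.

For such a word $w$, choose $a,a'\in\mathcal E_M$ for the pair $(x_w,y_w)$. As $M\to\infty$, we have $\gap(aw')\to\infty$ and $x_{aw'}\to\xi_0$, uniformly in $w$ and in its prefixes $w'$. This follows from Lemma \ref{lem.prod}(3) if $\ell(w')\le D$, and from Lemma \ref{lem.prod}(2) otherwise. Fix $M$ large. Then all $aw'$ lie in $\fC^+$, and $d(x_{aw},\xi_0)\le r/2$. Since $\gap(aw)\gg T$, Lemma \ref{lem.prod}(3) also gives $awa'\in\fC^+$ for large $T$. Thus $awa'\in\cR$, and symmetrically $awa'\in\cL$. The map $w\mapsto awa'$ is injective and changes $\mu$ and $\ell$ by bounded amounts, which proves the proposition.
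\end{proof}

The next lemma lets us hide an arbitrary word inside an element of $\cS$.

\begin{lemma}\label{lem.hide}
There is a finite set of letters containing, for every word $w$, letters $a,a'$ such that $\hat w:=awa'$ lies in $\fC^+\cap\fC^-$. If $s,s'\in\cS$ have sufficiently many blocks, depending on $w$, then $s\hat ws'\in\cS$. Moreover, $\cS$ is Zariski dense.
\end{lemma}

\begin{proof}
Choose $a'\in\mathcal E_M$ for $\eta=y_w$, and then $a\in\mathcal E_M$ for $\xi=x_{wa'}$. If $M$ is large, independently of $w$, two applications of Lemma \ref{lem.prod}(2) give $\hat w\in\fC^+\cap\fC^-$.

Write $s=s_1s_2$ with $s_1\in\B$. If $w'$ is a prefix of $\hat w$ and $\gap(s_2)$ is large, then $h=s_2w'$ satisfies the hypotheses of \eqref{eq.rule}, by Lemma \ref{lem.prod}(3). Hence $sw'\in\fC^+$. If $s''$ is a nonempty prefix of $s'$, two applications of \eqref{eq.rule} give $s\hat ws''\in\fC^+$. So $s\hat ws'\in\cR$, and symmetrically $s\hat ws'\in\cL$.

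The set $\cS$ is nonempty by Proposition \ref{prop.thick}. Its Zariski closure is a group, and so contains every $\hat w$. Finitely many translates of this closure therefore cover $\Ga_1a_0$, and it is all of $G$.
\end{proof}

\section{Renewal theory for the blocks}\label{sec.ren}
By Lemma \ref{lem.prod}(1), the functions $\sigma_\theta(s,\cdot)$, $s\in\cS$, are uniformly Lipschitz on $U$ and equal $\mu_\theta(s)+O(1)$. Consider the operator
$$
\mathsf L\phi(\xi)=\sum_{s\in\B}e^{-\psi(\sigma_\theta(s,\xi))}\phi(s\xi)
$$
on Lipschitz functions on $U$. Its weights are summable and uniformly log-Lipschitz, and its branches are uniform contractions. By the Ruelle-Perron-Frobenius theorem (see \cite{HH}), it has a simple leading eigenvalue $\Lambda>0$ and a spectral gap. There are a positive Lipschitz eigenfunction $\phi_0$ and an eigenprobability $\nu_0$, normalized by $\nu_0(\phi_0)=1$. We have $\wt(\B^n)\asymp\Lambda^n$. Lemma \ref{lem.code} gives $\Lambda\le1$, and Proposition \ref{prop.thick} gives $\wt(\cS)=\infty$. Hence $\Lambda=1$.

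\subsection*{The first moment and regularity of $u$}
For a positive Lipschitz function $\phi$ on $U$, define a measure $\mathbf Q_\phi$ on $\B^{\mathbb N}$ by giving the cylinder of $s\in\B^n$ the mass $\int e^{-\psi(\sigma_\theta(s,\xi))}\phi(s\xi)\,d\nu_0(\xi)$. These masses are consistent because $\Lambda=1$. For the probability measure $\mathbf Q=\mathbf Q_1$, they are comparable to $\wt(s)$.

\begin{proposition}\label{prop.reg}
We have $\sum_{s\in\B}\wt(s)\ell(s)<\infty$ and $u\in\operatorname{int}\fa^+$. There is $\bar t>0$ such that $\mu(\omega_1\cdots\omega_n)/n\to\bar tu$ for $\mathbf Q$-almost every $\omega$.
\end{proposition}

\begin{proof}
We first express $\mathbf Q$ through independent words, following the idea of Lalley \cite{Lal}. We have
$$
\mathbf Q_\phi=\sum_{s\in\B}s_*\mathbf Q_{\phi_s},\qquad\phi_s(\xi)=e^{-\psi(\sigma_\theta(s,\xi))}\phi(s\xi),
$$
where $s_*$ prepends the block $s$. Let $L/4$ bound the Lipschitz constants of the functions $\psi(\sigma_\theta(s,\cdot))$. If $\log\phi$ is $L$-Lipschitz, then $\log\phi_s$ is $L/2$-Lipschitz. Write $\phi_s=c_s+\phi'_s$ with $c_s=\frac12\inf\phi_s$. Then $\log\phi'_s$ is again $L$-Lipschitz, and $c_s\ge\kappa\,\nu_0(\phi_s)$ for a constant $\kappa>0$. Start with $\phi=1$ and iterate this decomposition on the functions $\phi'_s$. The mass remaining after $n$ steps is at most $(1-\kappa)^n$. We obtain
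$$
\mathbf Q=\sum_{s\in\cS}m(s)\,s_*\mathbf Q,
$$
where $m$ is a probability measure with support $\cS$. The number of blocks has an exponential tail under $m$, and $m(s)\gg\wt(s)$ for $s\in\B$. Thus $\mathbf Q$ is the law of an infinite concatenation of independent words with law $m$.

Let $R_T(\omega)$ be the number of $n\ge1$ with $\omega_1\cdots\omega_n\in\cW_T(M)$. Then $R_T\le MT$. By Proposition \ref{prop.thick}, $\limsup T^{-1}\int R_T\,d\mathbf Q>0$ for some $M$. So $R_T/T$ cannot tend to zero almost surely.

If $\sum m(s)\ell(s)=\infty$, then $\ell(\omega_1\cdots\omega_n)/n\to\infty$ almost surely, and $R_T=o(T)$. Hence this sum is finite, which proves the first assertion. Since $\cS$ is Zariski dense, the theorem recalled in Section \ref{sec.pre} applies to $m$. The $k$-th independent word has $\ell=o(k)$, so $\mu(\omega_1\cdots\omega_n)/n$ converges almost surely to a constant vector $\bar v\in\operatorname{int}\fa^+$. If $\bar v\notin\R u$, then $R_T=O(\sqrt T)$ almost surely. Therefore $\bar v$ is a positive multiple of $u$.
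\end{proof}

It follows that $\theta=\Pi$, and we drop it from the notation. Also $\psi\gg\|\cdot\|$ on $\fa^+$.

\subsection*{The transverse second moment}
Let $\mathbf P_\xi$ be the law of the Markov chain on $U$ that starts at $\xi_0=\xi$ and moves from $\xi_{n-1}$ to $\xi_n=s_n\xi_{n-1}$, where $s_n\in\B$ is chosen with probability
$$
p(s_n,\xi_{n-1}),\qquad p(s,\xi):=e^{-\psi(\sigma(s,\xi))}\phi_0(s\xi)/\phi_0(\xi).
$$
From here on, $\xi_n$ denotes the state of this chain. Its transition operator $P$ has a spectral gap, with stationary measure $\varpi=\phi_0\nu_0$. Write
$$
\sigma(s_n\cdots s_1,\xi)=t_nu+z_n,\qquad z_n\in u^\perp.
$$
The increments of $t_n$ are at least $1/\delta$. For $s\in\B^n$, we have $\mathbf P_\xi\{s_n\cdots s_1=s\}\asymp\wt(s)$. So Proposition \ref{prop.reg} gives $t_n/n\to\bar t$ and $z_n/n\to0$ in probability. In particular, $\mathbf E_\varpi t_1=\bar t$ and $\mathbf E_\varpi z_1=0$.

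\begin{lemma}\label{lem.clt}
For every $\xi\in U$, the vector $z_n/\sqrt n$ converges in law to a centered Gaussian with a nondegenerate covariance $\Sigma$ independent of $\xi$. Moreover,
\begin{equation}\label{eq.doob}
\mathbf E_\xi\max_{n\le j\le n+k}\|z_j-z_n\|\ll\sqrt k\qquad(k\ge1).
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $Y=\langle\eta,z_1\rangle$ has infinite variance under $\mathbf P_\varpi$ for some $\eta\in u^\perp$. Put $P_\tau\phi(\xi)=\mathbf E_\xi[e^{i\tau Y}\phi(\xi_1)]$. The first moment in Proposition \ref{prop.reg} gives $\|P_\tau-P\|=O(|\tau|)$ on Lipschitz functions. For small $\tau$, the operator $P_\tau$ therefore has a leading eigenvalue $\Lambda_\tau$, with an eigenfunction $\phi_\tau=1+O(|\tau|)$ normalized by $\varpi(\phi_\tau)=1$. Thus
$$
\Lambda_\tau=\varpi(P_\tau1)+\varpi\bigl((P_\tau-P)(\phi_\tau-1)\bigr)=\mathbf E_\varpi e^{i\tau Y}+O(\tau^2).
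$$
Fatou's lemma, applied to the symmetrization of $Y$, gives $(1-|\Lambda_\tau|)/\tau^2\to\infty$ as $\tau\to0$. Hence the characteristic function of $\langle\eta,z_n\rangle/\sqrt n$ tends to zero at every nonzero point. It follows that $\mathbf P_\xi\{\|z_n\|\le C\sqrt n\}\to0$ for every $C$. Then $\sum_{n\le MT}\mathbf P_\xi\{\|z_n\|\le C\sqrt T\}=o(T)$, contrary to Proposition \ref{prop.thick}. We conclude that $\sum_{s\in\B}\wt(s)\|z_s\|^2<\infty$.

The function $\xi\mapsto\mathbf E_\xi z_1$ is Lipschitz and has $\varpi$-mean zero. So it equals $\phi-P\phi$ for a Lipschitz function $\phi:U\to u^\perp$, and $z_n+\phi(\xi_n)$ is a martingale. Its increments are uniformly square integrable, and their conditional covariance is a Lipschitz function of the state. The martingale central limit theorem and Doob's inequality give the Gaussian limit and \eqref{eq.doob}.

Suppose that $\Sigma$ vanishes in a direction $\eta\in u^\perp$. Then the increments of $\langle\eta,z_n+\phi(\xi_n)\rangle$ vanish when the chain starts in $\operatorname{supp}\varpi$. This support contains the fixed point $s^+\in U$ of each $s\in\cS$. Since $\sigma(s,s^+)=\lambda(s)$, we get $\langle\eta,\lambda(s)\rangle=0$ for all $s\in\cS$. Benoist's theorem gives $\eta=0$.
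\end{proof}

\subsection*{The renewal theorem}
The following is a version of Kesten's theorem \cite{Kes}. We include a proof along the lines of \cite[Chapter XI]{Fel}.

\begin{lemma}\label{lem.ren}
For every compactly supported Lipschitz function $\Phi$ on $U\times\R$, uniformly in $\xi\in U$,
$$
V(\xi,T):=\sum_{n\ge0}\mathbf E_\xi\Phi(\xi_n,t_n-T)\longrightarrow\frac1{\bar t}\int\Phi\,d\varpi\,dt\qquad(T\to\infty).
$$
\end{lemma}

\begin{proof}
Only boundedly many $n$ contribute along each trajectory, so $V$ is bounded. The uniform Lipschitz bounds for $\sigma(s,\cdot)$ show that $V$ is Lipschitz. It satisfies
\begin{equation}\label{eq.ren}
V(\xi,T)=\Phi(\xi,-T)+\mathbf E_\xi V(\xi_1,T-t_1).
\end{equation}
Let $H(\xi,\tau)$ be a locally uniform limit of $V(\xi,T_j+\tau)$, where $T_j\to\infty$. Then $H(\xi_n,\tau-t_n)$ is a bounded martingale.

Fix $s\in\cS$, and put $\rho=\langle\lambda(s),u\rangle$ and $H'(\xi,\tau)=H(\xi,\tau-\rho)-H(\xi,\tau)$. Almost surely, for every $k$, the chain applies $s^{k+1}$ infinitely often. After the first $k$ factors, $\xi_n$ is within $O(4^{-k})$ of $s^+$. The change in the martingale over the last factor is then $H'(\xi_n,\tau-t_n)+O(4^{-k})$. Since the martingale converges, zero is a limit point of $H'(\xi_n,\tau-t_n)$. This is also a bounded martingale, so it tends to zero, and $H'=0$.

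The numbers $\rho$ generate a dense subgroup of $\R$. So $H$ does not depend on $\tau$, and the spectral gap of $P$ makes it constant. Integrate \eqref{eq.ren} against $\varpi$ and over $T\le T_j$. For large $j$, stationarity gives
$$
\int\Phi\,d\varpi\,dt=\mathbf E_\varpi\int_{T_j-t_1}^{T_j}V(\xi_1,T)\,dT.
$$
By dominated convergence, the right side tends to $\bar tH$. This identifies every limit $H$.
\end{proof}

Let $J_0$ be the centered Gaussian density on $u^\perp$ with covariance $\Sigma/\bar t$.

\begin{proposition}\label{prop.joint}
For all $\xi\in U$ and $\Phi\in C_c(U\times\R\times u^\perp)$,
$$
\lim_{T\to\infty}\sum_{n\ge0}\mathbf E_\xi\Phi\Bigl(\xi_n,t_n-T,\frac{z_n}{\sqrt T}\Bigr)=\frac1{\bar t}\int\Phi(\xi',t,z)J_0(z)\,d\varpi(\xi')\,dt\,dz.
$$
\end{proposition}

\begin{proof}
Boundedly many $n$ contribute along each trajectory. So it suffices to treat $\Phi=\Phi_1(\xi,t)\Phi_2(z)$ with Lipschitz factors. Fix a small $\e>0$, and put $n_\pm=\lfloor(1\pm\e)T/\bar t\rfloor$. With probability tending to one, $t_{n_-}\le(1-\e/2)T$ and $t_{n_+}\ge(1+\e/2)T$. Then only the indices $n_-<n<n_+$ contribute. By \eqref{eq.doob}, replacing $z_n$ by $z_{n_-}$ changes the sum by $O(\sqrt\e)+o(1)$. Condition on the first $n_-$ steps and apply Lemma \ref{lem.ren}. Then apply Lemma \ref{lem.clt} to $z_{n_-}$, and let $\e\to0$.
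\end{proof}

\section{The local limit theorem and counting in balls}\label{sec.main}
\subsection*{Words with a long initial or final piece}
Let $\mathcal X_D$ be the set of words that either have no cut and satisfy $\ell>D$, or factor as $psq$ in Lemma \ref{lem.fact} with $\ell(p)>D$ or $\ell(q)>D$. Note that $\mathcal X_0$ consists of all nonempty words.

\begin{proposition}\label{prop.tail}
Uniformly in $T\ge0$ and $D\ge0$,
$$
\wt\bigl(\{w\in\mathcal X_D:T\le t_w\le T+1\}\bigr)\ll\sum_{s\in\B,\ \ell(s)>D}\wt(s)\ell(s).
$$
The right side is finite and tends to zero as $D\to\infty$.
\end{proposition}

\begin{proof}
The last sentence follows from Proposition \ref{prop.reg}. Let $\mathcal X$ be the set on the left, which is finite. By Lemma \ref{lem.hide}, there is $n_0$ such that $s\hat ws'\in\cS$ whenever $w\in\mathcal X$ and $s,s'\in\cS$ have at least $n_0$ blocks. Words with fewer blocks have total weight at most $n_0$. By Proposition \ref{prop.thick}, there are $c>0$, independent of $\mathcal X$, and arbitrarily large $L$ such that the words $s\in\cS$ with at least $n_0$ blocks and $\ell(s)\le L$ have weight at least $cL$.

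For $v\in\cS$, let $\rho(v)$ be the number of representations $v=s\hat ws'$ with $s,s'\in\cS$ and $w\in\mathcal X$. For large $L$ as above, \eqref{eq.super} gives
\begin{equation}\label{eq.t1}
L^2\,\wt(\mathcal X)\ll\sum_{v\in\cS,\ \ell(v)\le3L}\wt(v)\rho(v).
\end{equation}

Suppose that two representations of $v$ have the same $s$, say $v=s\hat w_1s'_1=s\hat w_2s'_2$, with $\hat w_2$ longer. Then $\hat w_2=\hat w_1s''$ for a prefix $s''$ of $s'_1$. We have $\hat w_1\in\fC^-$ and $s''\in\fC^+$. By Lemma \ref{lem.prod}(2),
$$
t_{s''}=t_{\hat w_2}-t_{\hat w_1}+O(1)=O(1).
$$
Since $\psi\gg\|\cdot\|$ on $\fa^+$, Proposition \ref{prop.free}(1) bounds the number of letters of $s''$. So only boundedly many representations share the position of the first letter of $w$. By symmetry, the same is true for the last letter.

A cut of $v$ strictly inside $w$ is a cut of $w$. Hence the initial piece $p$ of $w$ lies in a single block of $v$. So does the final piece $q$, and so does $w$ itself if it has no cut. As $w\in\mathcal X_D$, its first or last letter lies in a block of $v$ with $\ell>D$. A block $s$ has at most $\ell(s)$ letters. Therefore $\rho(v)\ll\sum\ell(s)$, where the sum runs over the occurrences of blocks $s$ in $v$ with $\ell(s)>D$.

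For $v_1,v_2\in\B^*$ and $s\in\B$, Lemma \ref{lem.prod}(2) gives $\wt(v_1sv_2)\ll\wt(v_1)\wt(s)\wt(v_2)$. By Lemma \ref{lem.code}, the right side of \eqref{eq.t1} is thus at most a constant times $L^2\sum_{\ell(s)>D}\wt(s)\ell(s)$. Dividing by $L^2$ finishes the proof.
\end{proof}

Taking $D=0$ and using Proposition \ref{prop.free}(3), we obtain
\begin{equation}\label{eq.bdd}
\sup_{T\ge0}\wt\bigl(\{\ga\in\Ga:T\le t_\ga\le T+1\}\bigr)<\infty.
\end{equation}

\subsection*{Words with fixed initial and final pieces}
For Lipschitz functions $\kappa_1,\kappa_2$ on $\F$ and a compactly supported Lipschitz function $F$ on $\R\times u^\perp$, put
$$
\Theta_T(\ga)=\wt(\ga)\kappa_1(x_\ga)\kappa_2(y_\ga)F\Bigl(t_\ga-T,\frac{z_\ga}{\sqrt T}\Bigr),\qquad I(F)=\int F(t,z)J_0(z)\,dt\,dz.
$$

\begin{lemma}\label{lem.pq}
There are finite measures $\nu_p$ and $\nu'_q$ on $\F$, indexed by $p,q\in\Ga$, such that
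$$
\lim_{T\to\infty}\sum_{s\in\B^*}\Theta_T(psq)=\nu_p(\kappa_1)\nu'_q(\kappa_2)I(F).
$$
\end{lemma}

\begin{proof}
Constants may depend on $p,q$ and the test functions. Fix a large $k$. Words with fewer than $k$ blocks have finite total weight and contribute $o(1)$. Write any other word as $s=s's''$ with $s''\in\B^k$, and put $\xi=x_{s''}\in U$. Since $\gap(s'')\ge k$, Lemma \ref{lem.prod} gives
$$
\mu(psq)=\mu(s''q)+\sigma(s',\xi)+\sigma(p,s'\xi)+O(e^{-k}),
$$
and shows that $x_{psq}$ and $y_{psq}$ are within $O(e^{-k})$ of $ps'\xi$ and $y_{s''q}$. Make these substitutions in $\Theta_T$. The words $s'$ with $t_{s'}$ in a unit interval have bounded weight, and $\wt(\B^k)\le1$. So the total error is $O(e^{-k})$, uniformly in $T$.

For $s'\in\B^n$, we have $e^{-\psi(\sigma(s',\xi))}=\mathbf P_\xi\{s_n\cdots s_1=s'\}\,\phi_0(\xi)/\phi_0(s'\xi)$. For fixed $s''$, Proposition \ref{prop.joint} therefore applies to the sum over $s'$. The bounded shifts in $t$ do not affect the integral, and those in $z$ disappear on dividing by $\sqrt T$. The sum over $s'$ is $O(\wt(s''))$, so we may pass to the limit in the sum over $s''$. The resulting limit is $\nu_p(\kappa_1)\nu'_{q,k}(\kappa_2)I(F)$, where
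\begin{align*}
\nu_p(\kappa_1)&=\frac1{\bar t}\int_Ue^{-\psi(\sigma(p,\xi))}\kappa_1(p\xi)\,d\nu_0(\xi),\\
\nu'_{q,k}(\kappa_2)&=\sum_{s''\in\B^k}\wt(s''q)\phi_0(x_{s''})\kappa_2(y_{s''q}).
\end{align*}
Every limit point of the original sum is within $O(e^{-k})$ of this number. Hence the limit exists, and the measures $\nu'_{q,k}$, which have bounded mass, converge as $k\to\infty$.
\end{proof}

\subsection*{Proof of Theorems \ref{thm.cnt} and \ref{thm.llt}}
Alternatives (a) and (b) exclude each other. We have assumed that (b) fails, and Proposition \ref{prop.reg} gives $u\in\operatorname{int}\fa^+$.

Decompose $\Ga$ by Proposition \ref{prop.free}(3), and decompose each word by Lemma \ref{lem.fact}. Apart from a negligible set and the elements coming from words without cuts, each $\ga\in\Ga$ is uniquely a product $f_ipsqf'_j$. Here $s\in\B^*$, the word $p\in\mathcal P$ has its first letter in $\A_i$, and $q\in\mathcal Q$ has its last letter in $\A'_j$. Finitely many $p,q$ satisfy $\ell(p),\ell(q)\le D$, and Lemma \ref{lem.pq} applies to each of them. By Proposition \ref{prop.tail}, the remaining terms contribute an amount that tends to zero as $D\to\infty$, uniformly for large $T$. Hence
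\begin{equation}\label{eq.final}
\lim_{T\to\infty}\sum_{\ga\in\Ga}\Theta_T(\ga)=(\tilde\nu\otimes\tilde\nu')(\kappa_1\otimes\kappa_2)\,I(F),
\end{equation}
where $\tilde\nu=\sum_{i,p}\nu_{f_ip}$ and $\tilde\nu'=\sum_{j,q}\nu'_{qf'_j}$. By \eqref{eq.bdd}, the product measure has finite mass $c_0$, and \eqref{eq.final} extends to continuous test functions. Put $J=c_0J_0$, and apply \eqref{eq.final} to $e^{\delta t}F(t,z)$. This gives the formula in Theorem \ref{thm.llt}(1), with $\tilde\nu\otimes\tilde\nu'$ for the flag distribution.

Next consider the ball $\|\mu(\ga)\|\le T$. By \eqref{eq.bdd}, the elements with $t_\ga<T-M$ number $O(e^{\delta(T-M)})$. For the others, put $t=t_\ga-T$ and $z=z_\ga/\sqrt T$. The ball condition becomes
$$
t+\tfrac12\|z\|^2\le-t^2/(2T),\qquad -M\le t\le0.
$$
The limiting region $\{-M\le t\le-\|z\|^2/2\}$ is compact and has a boundary of measure zero. Approximate its indicator from above and below, and then let $M\to\infty$. Since
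$$
\int_{u^\perp}\int_{-\infty}^{-\|z\|^2/2}e^{\delta t}J(z)\,dt\,dz=\frac1\delta\int_{u^\perp}J(z)e^{-\delta\|z\|^2/2}\,dz=c,
$$
we obtain $e^{-\delta T}N(T)\to c$, together with the corresponding limit for the flags. As (b) fails, $c>0$. This proves Theorem \ref{thm.cnt}, and shows that $\tilde\nu$ and $\tilde\nu'$ are finite and nonzero.

It remains to identify these measures. The elements that contribute to \eqref{eq.final} have $\mu(\ga)=Tu+O(\sqrt T)$, so their gaps tend to infinity. Hence both measures are supported on the limit set. Inversion exchanges $x_\ga$ and $y_\ga$ and preserves balls, so $\tilde\nu$ and $\tilde\nu'$ are multiples of one probability measure $\nu$. Finally, fix $g\in\Ga$ and replace $\ga$ by $g\ga$ in \eqref{eq.final}. By Lemma \ref{lem.prod}(3), up to $o(1)$ this replaces $\mu(\ga)$ by $\mu(\ga)+\sigma(g,x_\ga)$ and $x_\ga$ by $gx_\ga$, and leaves $y_\ga$ unchanged. Therefore
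$$
\int\kappa_1\,d\nu=\int e^{-\psi(\sigma(g,\xi))}\kappa_1(g\xi)\,d\nu(\xi).
$$
Thus $\nu$ is a $(\Ga,\psi)$-Patterson-Sullivan measure, and Theorem \ref{thm.llt} follows. \qed

\end{document}
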